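\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\LL{{\mathcal L}}
\def\ol{\overline}

\title{Knotted holomorphic lines in $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct continuum many topologically distinct proper holomorphic embeddings of $\C$ in $\C^2$. The same is done for every Riemann surface of finite topological type that embeds properly in $\C^2$. We also construct an unknotted proper holomorphic embedding of the unit disc.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Abhyankar, Moh and Suzuki~\cite{AM,Su}, a polynomial embedding of $\C$ in $\C^2$ can be straightened by an automorphism. This fails for proper holomorphic embeddings~\cite{FGR,BF}, which fall into uncountably many classes modulo automorphisms~\cite{DKW}. These results leave open whether such an embedding can always be straightened by a homeomorphism. Problem~1.102 of Kirby's list~\cite{K} asks this for $\C$ and for the unit disc $\Delta$. Baader, Kutzschebauch and Wold~\cite{BKW} found knotted discs, and Hayden~\cite{H} later found exotically knotted pairs of complex curves of every finite topological type other than the plane. Both constructions place a bounded piece of an algebraic curve in a Fatou-Bieberbach domain, so they produce hyperbolic curves. The problem for $\C$ is recorded as open in~\cite[\S2.4]{F}. Here we solve it.

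\begin{theorem} \label{line}
There is a proper holomorphic embedding of $\C$ in $\C^2$ whose complement has non-abelian fundamental group. In particular, it is topologically knotted.
\end{theorem}

Our example is a straight line, viewed inside a Fatou-Bieberbach domain, that is, a domain in $\C^2$ biholomorphic to $\C^2$. The method applies to other curves as well, and it gives the largest possible number of knot types.

\begin{theorem} \label{main}
Let $C \subset \C^2$ be a connected, properly embedded, smooth complex curve with finitely generated $H_1(C;\Z)$. Then there are continuum many Fatou-Bieberbach domains $\Omega \supset C$ for which the groups $\pi_1(\Omega \setminus C)$ are pairwise non-isomorphic. The biholomorphisms $\Phi: \Omega \to \C^2$ can be chosen arbitrarily close to the identity on any given compact set.
\end{theorem}

Each restriction $\Phi|_C$ is a proper holomorphic embedding of the same Riemann surface $C$. This gives the following statement.

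\begin{corollary}
If a Riemann surface of finite topological type embeds properly and holomorphically in $\C^2$, then it has continuum many topologically distinct such embeddings. In particular, $\R^4$ contains continuum many topologically distinct, properly embedded, area-minimizing planes that are conformally equivalent to $\C$.
\end{corollary}

The survey~\cite{F} also asks the opposite question: can the disc be unknotted?

\begin{theorem} \label{disc}
There is a proper holomorphic embedding $f: \Delta \to \C^2$ such that the pair $(\C^2,f(\Delta))$ is diffeomorphic to $(\R^4,\R^2)$.
\end{theorem}

The domains of Theorem~\ref{main} are increasing unions of images of balls under automorphisms. In order to exhaust $C$, we must repeatedly join the components in which $C$ meets such a ball. This creates loops, and filling them in could destroy all knottedness. We therefore arrange that these loops link other pieces of $C$ inside the next ball. A homological argument in the spirit of Stallings~\cite{St} then shows that certain twisted cohomology classes, indexed by the odd primes, survive. A second construction, based on braid monodromy, eliminates one prime at a time.

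The invariant is defined in Section~2, and the two constructions are carried out in Sections~3 and~4. Theorems~\ref{line} and~\ref{main} are proved in Section~5, and Theorem~\ref{disc} in Section~6.

\section{Twisted cohomology}

Let $C$ be as in Theorem~\ref{main}, and let $h$ be an entire function that vanishes exactly on $C$, to first order. The linking number $\mathrm{lk}$ of a loop with $C$ is the winding number of $h$ along the loop. We fix a compact set $C_0 \subset C$ such that $H_1(C_0) \to H_1(C)$ is onto. We also fix a null-homotopic loop $\gamma$ in $\C^2 \setminus C$, to be specified in Section~5. Whenever we change coordinates by an automorphism, these data are transported along. The open ball of radius $r$ about the origin is denoted by $B_r$.

For an odd prime $q$, put $\lambda=e^{2\pi i/q}$. Let $\LL_q$ be the rank one complex local system on $\C^2 \setminus C$ with monodromy $\lambda^{\mathrm{lk}}$, extended by zero to a sheaf on $\C^2$. A meridian circle has no cohomology with coefficients in $\LL_q$. Hence
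$$H^*(X;\LL_q)=H^*(X \setminus C;\LL_q)$$
if $X$ is open, or if $X$ is a compact surface meeting $C$ transversally in interior points. When $X \setminus C$ is connected, $H^1(X \setminus C;\LL_q)$ is the space of cocycles
$$u: \pi_1(X \setminus C) \to \C, \qquad u(\alpha\beta)=u(\alpha)+\lambda^{\mathrm{lk}(\alpha)}u(\beta),$$
modulo the multiples of $\lambda^{\mathrm{lk}}-1$. Since $\mathrm{lk}(\gamma)=0$, classes can be evaluated on $\gamma$. For an open or compact set $X$ containing $\gamma$, we define
$$S(X)=\{q : \text{some class in } H^1(X;\LL_q) \text{ is non-zero on } \gamma\}.$$
This set of odd primes has the following properties.

\smallskip
\begin{enumerate}
\item[(S1)] If $X \subset X'$, then $S(X') \subset S(X)$.
\item[(S2)] If $K$ and $M \subset C$ are compact, then $S(K \cup M)=S(K)$, because $\LL_q$ vanishes on $C$.
\item[(S3)] If $U$ is open, then $q \in S(U)$ if and only if $\gamma$ is non-zero in $H_1(U \setminus C;\LL_q^*)$. Hence $S(\bigcup U_n)=\bigcap S(U_n)$ for increasing sequences of open sets.
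\end{enumerate}
\smallskip

Let $K \supset \gamma$ be compact and subanalytic. A triangulation compatible with $K$ and $C$ provides a basis of open \emph{regular neighbourhoods} $U$ of $K$. For these, the inclusions $K \subset U$ and $K \cap C \subset U \cap C$ are homotopy equivalences. The sets $U \setminus C$ have finite homotopy type, and the inclusions among them are homotopy equivalences. Since $H^1(K;\LL_q)$ is the direct limit of the groups $H^1(U;\LL_q)$, we have $S(U)=S(K)$.

The next lemma reduces the preservation of $S$ to a question about ordinary homology. It is a relative of Stallings' theorem~\cite{St}, and its last step is the familiar argument for cyclic covers of prime order in knot concordance~\cite{CG}.

\begin{lemma} \label{homology}
Let $U \subset U'$ be open sets containing $\gamma$ and $C_0$, such that $X=U \setminus C$ and $X'=U' \setminus C$ have finite homotopy type. Suppose that $U'$ is contractible and equals $\{\rho<0\}$ for a continuous plurisubharmonic function $\rho$ on $\C^2$. If $H_1(X;\F_q) \to H_1(X';\F_q)$ is injective for all odd primes $q$, then $S(U')=S(U)$.
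\end{lemma}

\begin{proof}
We first use coefficients in $\F_q$. By the maximum principle, a cycle in $C \cap U'$ that bounds in $C$ already bounds in $C \cap U'$. Since $C_0 \subset U$, it follows that $H_1(C \cap U) \to H_1(C \cap U')$ is onto. The map
$$H_1(C \cap U') \cong H_3(U',X') \longrightarrow H_2(X')$$
is onto as well, because $U'$ is contractible. By naturality of the Thom isomorphism, $H_2(X) \to H_2(X')$ is onto. Together with the hypothesis, this gives $H_2(X',X;\F_q)=0$.

Let $\Lambda$ be the localization of $\Z[\lambda]$ at the prime ideal $(1-\lambda)$. It is a discrete valuation ring with residue field $\F_q$. The system $\LL_q^*$ is defined over $\Lambda$ and becomes trivial over $\F_q$. Let $A$ be the second homology of $(X',X)$ with these twisted $\Lambda$-coefficients. It is finitely generated, and $A \otimes \F_q$ embeds in $H_2(X',X;\F_q)=0$ by the universal coefficient theorem. So $A=0$ by Nakayama's lemma. As $\C$ is flat over $\Lambda$, the map $H_1(X;\LL_q^*) \to H_1(X';\LL_q^*)$ is injective. Now apply (S3).
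\end{proof}

\section{Polynomially convex sets}

We call a compact set \emph{admissible} if it is subanalytic, polynomially convex, and contains $\gamma$ and $C_0$. The aim of this section is to enclose an admissible set in an image of a large ball without changing $S$.

\begin{proposition} \label{engulf}
Let $K$ be admissible and let $B$ be an open ball containing $K$. There are automorphisms $\varphi$ of $\C^2$, arbitrarily close to the identity on $K$, such that $S(\varphi^{-1}(B))=S(K)$.
\end{proposition}

We will use three standard facts about a polynomially convex compact set $K \subset \C^2$, which may be empty.

\smallskip
\begin{enumerate}
\item[(P1)] Let $A \subset \C^2$ be a closed complex curve, possibly singular. Let $M \subset A$ be a compact set containing $K \cap A$, such that $A \setminus M$ has no relatively compact component. Then $K \cup M$ is polynomially convex (see~\cite[Lemma~2]{W1}).
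\item[(P2)] If $K$ is a disjoint union of compact sets $K_j$, and each $K_j' \subset K_j$ is polynomially convex, then so is $\bigcup K_j'$. This follows from the Oka-Weil theorem.
\item[(P3)] The complement of $K$ is connected, and $K$ has a basis of Stein Runge neighbourhoods. The first integral homology of such a neighbourhood is torsion-free~\cite{AN}.
\end{enumerate}
\smallskip

Our automorphisms come from the following version of the Anders\'en-Lempert theorem~\cite{AL}.

\begin{theorem}[Forstneri\v c and Rosay \cite{FR}] \label{FR}
Let $Z \subset \C^2$ be compact, and let $\psi_t$, $0 \leq t \leq 1$, be a smooth isotopy of injective holomorphic maps from a neighbourhood of $Z$ to $\C^2$, with $\psi_0=\mathrm{id}$. If all the sets $\psi_t(Z)$ are polynomially convex, then $\psi_1$ is a uniform limit of automorphisms of $\C^2$ on some neighbourhood of $Z$.
\end{theorem}

Below, a \emph{closed disc} is the image of $\ol{\Delta}$ under a holomorphic embedding defined near $\ol{\Delta}$.

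\begin{lemma} \label{move}
Let $K$ be polynomially convex, let $B \supset K$ be a ball, and let $H$ be a closed complex curve disjoint from $K$. Let $E \subset H$ be a finite disjoint union of points and of closed discs in the smooth part of $H$. Then there is an injective holomorphic map $\psi$, defined near $K \cup E$, which is the identity near $K$, maps $E$ into $C \setminus \ol{B}$, and is a uniform limit of automorphisms near $K \cup E$.
\end{lemma}

\begin{proof}
Write each component of $E$ as $F_j(Z_j)$, where $Z_j$ is $\ol{\Delta} \times \{0\}$ or the origin, and $F_j$ is biholomorphic near $Z_j$. We construct an isotopy in two stages, both constant near $K$. In the first stage we use the maps $F_j(tF_j^{-1}(z))$, where $t$ decreases from $1$ to a small number $\delta>0$. The images of $K \cup E$ are polynomially convex by (P1).

Next, choose smooth paths $F_{j,s}$, $0 \leq s \leq 1$, of germs of biholomorphisms at the origin, with $F_{j,0}=F_j$, such that $F_{j,1}$ maps the first axis into $C \setminus \ol{B}$. We may assume that for each $s$ the points $F_{j,s}(0)$ are distinct and lie outside $K$. In the second stage we use the maps $F_{j,s}(\delta F_j^{-1}(z))$. For small $\delta$, each set $F_{j,s}(\delta Z_j)$ is an analytic subset of the convex set $F_{j,s}(\ol{B}_\delta)$, hence polynomially convex. The union of $K$ and the points $F_{j,s}(0)$ has arbitrarily small polynomially convex neighbourhoods. By (P2) and compactness of $[0,1]$, the images of $K \cup E$ are thus polynomially convex for all $s$, once $\delta$ is small enough. Theorem~\ref{FR} applies.
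\end{proof}

The second lemma cuts an algebraic curve into discs. Its proof adapts Wold's method for pushing arcs to infinity~\cite[Lemma~1]{W2}, which builds on~\cite{BFo}.

\begin{lemma} \label{cut}
Let $K \subset B_R$ be polynomially convex, and let $H$ be an algebraic curve disjoint from $K$. There are automorphisms $\varphi$, arbitrarily close to the identity on $K$, with the following property. For almost all $r<R$, the set $\varphi(H) \cap \ol{B}_r$ is a finite disjoint union of closed discs in the smooth part of $\varphi(H)$, transverse to $\partial B_r$.
\end{lemma}

\begin{proof}
Choose unitary coordinates $(x,y)$ such that $x$ is proper on $H$. The normalization of $H$ is a finite union of punctured compact surfaces. We cut it into open topological discs along finitely many disjoint properly embedded copies of $\R$ that avoid the singular points. Let $\Gamma \subset H$ consist of these arcs and the singular points. Near a puncture, $x$ is a cyclic covering. We can therefore arrange the following, for some large $r_1$ with $K \subset \{|x|<r_1\}$. The set $\Gamma_0=\Gamma \cap \{|x| \leq r_1\}$ consists of finitely many compact arcs and points, and the rest of $\Gamma$ consists of graphs $y=y_i(x)$ over pairwise disjoint radial rays, starting at points $x_i$ with $|x_i|=r_1$.

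The arcs of $\Gamma_0$ lie in disjoint closed discs in the smooth part of $H$. By Lemma~\ref{move}, there is an automorphism $\psi$, close to the identity near $K$, such that $Z=\psi^{-1}(\ol{B}_R)$ is disjoint from $\Gamma_0$. Choose $r_2>r_1$ with $Z \subset \{|x|<r_2,\ |y|<r_2\}$. The slice of $Z$ over $x_i$ is polynomially convex, so some path in its complement joins $y_i(x_i)$ to a point with $|y|>r_2$. This path also avoids the slices over all nearby values of $x$.

Define a continuous function $v$ on the union of $r_1\ol{\Delta}$ and the rays as follows. Put $v=0$ on $r_1\ol{\Delta}$. Let $y_i+v$ run through the above path on a short initial segment of the $i$-th ray, and stay constant afterwards. By Mergelyan's theorem, on the part of this union where $|x| \leq r_2$, we can approximate $v$ by a polynomial $\tilde v$. The shear $\tau(x,y)=(x,y+\tilde v(x))$ is then close to the identity on $K$, and $\tau(\Gamma) \cap Z=\emptyset$.

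With $\varphi=\psi \circ \tau$, the set $\varphi(\Gamma)$ misses $\ol{B}_R$. For almost all $r<R$, the set $\varphi(H) \cap \ol{B}_r$ is thus a compact surface with real-analytic boundary, transverse to $\partial B_r$, that lies in the open discs obtained by cutting. By the maximum principle it has no holes, so its components are closed discs.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{engulf}]
For a large generic $r$, one component $M$ of $C \cap \ol{B}_r$ contains $K \cap C$. The set $K \cup M$ is admissible by (P1), and $S(K \cup M)=S(K)$. By (S1) we are also free to enlarge $B$. So we may assume that $K \cap C$ is connected and that $B$ is centred at the origin.

The polyhedron $K$ is a retract of a Runge neighbourhood, so $H_1(K;\Z)$ is free of some finite rank $k$, by (P3). Every class in $H^1(K;\Z)$ extends to a Stein neighbourhood, where it is represented by a holomorphic function without zeros. By the Oka-Weil theorem, there are therefore polynomials $g_1,\ldots,g_k$ without zeros on $K$ whose winding numbers define an isomorphism $H_1(K;\Z) \to \Z^k$. Put $H=\{g_1 \cdots g_k=0\}$. Then
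\begin{equation} \label{detect}
H_1(K;\F_q) \longrightarrow H_1(\C^2 \setminus H;\F_q) \quad \text{is injective for all } q.
\end{equation}
We apply Lemma~\ref{cut} to a larger ball and change coordinates by the resulting automorphism. After enlarging $B$ slightly, we may assume that $E=H \cap \ol{B}$ is a disjoint union of closed discs in the smooth part of $H$, transverse to $\partial B$.

Let $\psi$ be given by Lemma~\ref{move}, and let $\psi_\nu$ be automorphisms that converge to $\psi$ near $K \cup E$. Near $E$, the function $h \circ \psi$ defines $H$. Hence, for large $\nu$, some union $E_\nu$ of components of $\psi_\nu^{-1}(C) \cap \ol{B}$ is $\mathcal{C}^1$-close to $E$. Choose a regular neighbourhood $U$ of $K$ and a compact neighbourhood $Y \subset B \setminus H$ of $\ol{U}$, such that $\psi_\nu \to \mathrm{id}$ near $Y$. Fix $\nu$ so large that
\begin{enumerate}
\item[(i)] $U':=\psi_\nu(B)$ contains $U$,
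\item[(ii)] $\psi_\nu^{-1}|_U$ is homotopic in $Y$ to the inclusion,
\item[(iii)] an isotopy of $\ol{B}$ that fixes $Y$ carries $E_\nu$ to $E$.
\end{enumerate}

Let $\sigma$ be a $1$-cycle modulo $q$ in $U \setminus C$ that bounds in $U' \setminus C$. Then $\psi_\nu^{-1}(\sigma)$ bounds in $B \setminus E_\nu$. By (ii) and (iii), $\sigma$ bounds in $B \setminus H$, and so it bounds in $U$ by~\eqref{detect}. Since $U \cap C$ is connected, $\sigma$ is homologous in $U \setminus C$ to a multiple of a meridian. This multiple is $\mathrm{lk}(\sigma)$, which vanishes modulo $q$. Thus $H_1(U \setminus C;\F_q) \to H_1(U' \setminus C;\F_q)$ is injective, and Lemma~\ref{homology} gives $S(U')=S(U)=S(K)$. We take $\varphi=\psi_\nu^{-1}$.
\end{proof}

\section{Braided curves}

A complex curve that projects properly onto a disc is a braided surface, and each branch point imposes one relation on the meridians in a fibre (see~\cite{R}). In this section we modify these relations so that they affect only one prime.

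\begin{proposition} \label{kill}
Let $K$ be admissible and let $p$ be an odd prime. There is an admissible set $K' \supset K$ with $S(K')=S(K) \setminus \{p\}$.
\end{proposition}

We apply Proposition~\ref{engulf} to a very large ball, and change coordinates by the resulting automorphism followed by an affine map. In this way we may assume that
$$0 \in C, \qquad K \subset B_{1/2}, \qquad S(B_4)=S(K).$$
Choose $r \in (3,4)$ and $R>4$ such that $\partial B_r$ and $\partial B_R$ are transverse to $C$, and $\gamma$ is null-homotopic in $B_{R/3} \setminus C$. Since $C$ need not be algebraic, a linear projection will not do. We use high powers instead, as in Bishop's construction of special analytic polyhedra~\cite{B}.

\begin{lemma} \label{power}
For every large $N$ there is a number $c$ with $1 \leq |c| \leq 2$ such that $f=x^N-cy^N$ satisfies $|f|>(s/2)^N$ on $C \cap \partial B_s$, for $s=r$ and $s=R$.
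\end{lemma}

\begin{proof}
Put $\epsilon=2^{-N/2}$ and $w=(x/y)^N$. On $\partial B_s$ we have $(s/2)^N \leq \epsilon \max(|x|,|y|)^N$. So at a point of $\partial B_s$ where $|f| \leq (s/2)^N$, we get $|w-c| \leq \epsilon \max(1,|w|)$, and hence $|w| \leq 3$ and $|w-c| \leq 3\epsilon$. Cover the compact real curve $C \cap \partial B_s$ by $O(1/\epsilon)$ balls of radius $\epsilon$. Since $N\epsilon \to 0$, the derivative of $w$ is $O(N)$ on each of these balls that meets $\{|w| \leq 3\}$. The values of $c$ to be avoided thus lie in $O(1/\epsilon)$ discs of radius $O(N\epsilon)$. Their total area $O(N^2\epsilon)$ tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{kill}]
Fix $f$ as in Lemma~\ref{power}, with $N \geq 3$, and put $T=(R/2)^N$. Note that $|f| \leq 2s^N$ on $\ol{B}_s$.

\smallskip
\emph{Step 1: a fibration.} The open sets
$$V=\{|f|<2\} \cap B_r, \qquad V'=\{|f|<2\} \cap B_{R+1}$$
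are star-shaped, and $K \subset V \subset B_4$. As $|f|>2$ on $C \cap \partial B_r$, the set $C \cap V$ is a union of components of $C \cap V'$. The first homology groups of $V \setminus C$ and $V' \setminus C$ are freely generated by the meridians of the components. So Lemma~\ref{homology} gives $S(V')=S(V)=S(K)$.

At a point where a non-zero level set of $f$ is tangent to $\partial B_R$, we have $x^N=\mu|x|^2$ and $-cy^N=\mu|y|^2$ for some $\mu \in \C$. At such a point
$$|f|=|x|^N+|c||y|^N \geq (R/\sqrt{2})^N>T.$$
For $0<|t| \leq T$, the sets $f^{-1}(t) \cap \ol{B}_R$ are therefore copies of the Milnor fibre of $f$, a compact connected surface with non-empty boundary.

We now approximate $f$ closely on $\ol{B}_R$ by a generic polynomial $g$. Then the critical points of $g|_{C \cap \ol{B}_R}$ are non-degenerate, and their critical values have distinct arguments and moduli different from $0$, $1$ and $T$. For $Y \subset T\ol{\Delta}$, write
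$$W(Y)=g^{-1}(Y) \cap \ol{B}_R.$$
If the approximation is close enough, then $K \subset W(\ol{\Delta}) \subset V'$ and $B_{R/3} \subset W(T\ol{\Delta})$. Thus
\begin{equation} \label{ends}
S(W(\ol{\Delta}))=S(K), \qquad S(W(T\ol{\Delta}))=\emptyset.
\end{equation}
Moreover $|g|>T$ on $C \cap \partial B_R$. Let $t_j$ be the critical values of $g|_{C \cap B_R}$ in the annulus $\{1 \leq |t| \leq T\}$. Over the remaining points of this annulus, the pairs $(W(t),W(t) \cap C)$ form a locally trivial fibration, by Ehresmann's theorem. The fibres are connected and have non-empty boundary. Each meets $C$ in at least $N \geq 3$ interior points, by Rouch\'e's theorem, since $f|_C$ vanishes to order at least $N$ at the origin.

Let $\alpha_j$ be the radial segment from the unit circle to $t_j$, and put $\Theta=\ol{\Delta} \cup \bigcup \alpha_j$. The set $T\ol{\Delta} \setminus \Theta$ is a half-open annulus over which the fibration is locally trivial. So $W(T\ol{\Delta} \setminus \Theta)$ has no compactly supported cohomology with coefficients in $\LL_q$. It follows that every class in $H^1(W(\Theta);\LL_q)$ extends to $W(T\ol{\Delta})$.

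\smallskip
\emph{Step 2: twisting the relations.} Fix $j$, and identify all fibres over $\alpha_j \setminus \{t_j\}$ with one such fibre $F$, taken over an interior point of $\alpha_j$. As $t$ tends to $t_j$, two points of $F \cap C$ collide along a vanishing arc $\delta$. Let $a$ and $b$ be their meridians, based along $\delta$. If $\alpha_j^+$ is a terminal segment of $\alpha_j$, then $W(\alpha_j^+)$, together with its part of $C$, is the mapping cylinder of the map that collapses $\delta$. A class $[u] \in H^1(F;\LL_q)$ therefore extends to $W(\alpha_j^+)$ if and only if it vanishes on $\delta$, that is, if and only if
$$\ell(u):=u(a)-u(b)=0.$$

Join the end point of $\delta$ belonging to $b$ to a third point of $F \cap C$, by an arc that is otherwise disjoint from $\delta$ and $C$. Choose a meridian $m$ of the third point such that $bm$ encircles this arc. Let $D \subset F$ be the image of a thin disc neighbourhood of $\delta$ under the $p$-th power of the Dehn twist about that encircling curve. Then $D$ contains two points of $C$. For the appropriate direction of the twist, their meridians are $a$ and $b'=(bm)^p\,b\,(bm)^{-p}$. The space $H^1(D;\LL_q)$ is one-dimensional, with coordinate $\ell'(u):=u(a)-u(b')$. The cocycle rule gives
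$$\ell'(u)=\ell(u)+\lambda(1-\lambda)(1+\lambda^2+\ldots+\lambda^{2p-2})\,(u(b)-u(m)).$$
The elements $a$, $b$, $m$ are part of a free basis of $\pi_1(F \setminus C)$, so a cocycle can take arbitrary values on them. Since $q$ is odd, we conclude:
\begin{equation} \label{dichotomy}
\ell'=\ell \ \text{ if } q=p, \qquad \ell'(\ker \ell)=\C \ \text{ if } q \neq p.
\end{equation}

\smallskip
\emph{Step 3: the set $K'$.} We may take $D$ to be subanalytic and contained in the interior of $F$. Transport it by the flow of a real-analytic lift of the radial vector field. This gives discs $D_t \subset W(t)$, for $t$ in a short closed segment $I_j$ in the interior of $\alpha_j$, each containing exactly two points of $C$, both in its interior. We do this for every $j$ and set
$$K'=W\Big(\Theta \setminus \bigcup_j \mathrm{int}\, I_j\Big) \cup \bigcup_j \bigcup_{t \in I_j} D_t.$$
This is a compact subanalytic set that contains $W(\ol{\Delta})$, and hence $K$.

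The polynomial hull of $K'$ lies in the polynomially convex set $W(\Theta)$. Let $t \in \mathrm{int}\, I_j$ and $z \in W(t) \setminus D_t$. By (P1), there is a polynomial $Q$ with $|Q(z)|>1>\max_{D_t}|Q|$. Choose a continuous function $\chi: \Theta \to [0,1]$, supported in $I_j$, that equals $1$ only at $t$. By Mergelyan's theorem, $\chi$ is a uniform limit of polynomials on $\Theta$. For large $k$, the function $Q \cdot (\chi \circ g)^k$ separates $z$ from $K'$. So $K'$ is polynomially convex, and thus admissible.

Let $\xi \in H^1(W(\ol{\Delta});\LL_q)$. Transport along $\alpha_j$ turns $\xi$ into a class $[u_j]$ on the $j$-th fibre $F$. By the Mayer-Vietoris sequence, $\xi$ extends to $K'$ if and only if $\ell'(u_j) \in \ell'(\ker \ell)$ for all $j$. Likewise, it extends to $W(\Theta)$ if and only if $\ell(u_j)=0$ for all $j$. If $q \neq p$, then every $\xi$ extends to $K'$, by~\eqref{dichotomy}. If $q=p$, then every $\xi$ that extends to $K'$ also extends to $W(\Theta)$, hence to $W(T\ol{\Delta})$. In view of~\eqref{ends}, this proves that $S(K')=S(K) \setminus \{p\}$.
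\end{proof}

\section{Fatou-Bieberbach domains}

We now alternate the two propositions, using the push-out method of Dixon and Esterle~\cite{DE}. Fix a ball $B$ and a number $0<\epsilon<1$.

First we specify $\gamma$. Take a small ball $B'$ centred on $C$, whose closure is disjoint from $\ol{B}$, and holomorphic coordinates $(s,t)$ on $B'$, vanishing at the centre, in which $C=\{t=0\}$. For small $\eta>0$, the disc
$$D_0=\{t=s^2-\eta^2,\ |s| \leq 2\eta\}$$
is polynomially convex and meets $C$ transversally in two points. Let $a,b \in \pi_1(D_0 \setminus C)$ be their meridians, and put $\gamma=ab^{-1}$. This loop is null-homotopic in $B' \setminus C$, whose fundamental group is $\Z$. On the other hand, the cocycle on $D_0 \setminus C$ with $u(a)=1$ and $u(b)=0$ satisfies $u(\gamma)=1$, for every $q$.

A union of two disjoint closed balls is polynomially convex, so $\ol{B} \cup D_0$ is polynomially convex by (P2). Adding the intersection of $C$ with a large closed ball, we obtain an admissible set $K_0$. By (S2), the set $S(K_0)$ consists of all odd primes.

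\begin{proposition} \label{prescribe}
For every set $P$ of odd primes, there are a domain $\Omega \supset C \cup K_0$ with $S(\Omega)=P$ and a biholomorphism $\Phi: \Omega \to \C^2$ with $|\Phi-\mathrm{id}|<\epsilon$ on $K_0$.
\end{proposition}

\begin{proof}
Let $p_0,p_1,\ldots$ be the odd primes, and put $\Phi_0=\mathrm{id}$. Suppose that an admissible set $K_n$ and an automorphism $\Phi_n$ have been constructed. Choose $R_n>n+1$ with $\Phi_n(K_n) \subset B_{R_n-1}$. Apply Proposition~\ref{engulf} to the ball $B_{R_n+1}$, in the coordinates $\Phi_n$. We obtain an automorphism $\Phi_{n+1}$ with $|\Phi_{n+1}-\Phi_n|<2^{-n-2}\epsilon$ on $K_n$, such that the admissible set
$$K_n'=\Phi_{n+1}^{-1}(\ol{B}_{R_n})$$
contains $K_n$ in its interior and satisfies $S(K_n')=S(K_n)$. Add to $K_n'$ the intersection of $C$ with a closed ball containing $K_n' \cup B_n$. By (P1) and (S2), the result is admissible and has the same invariant $S$. If $p_n \in P$, call it $K_{n+1}$. If $p_n \notin P$, let $K_{n+1}$ be obtained from it by Proposition~\ref{kill}, with $p=p_n$.

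The set $\Omega=\bigcup K_n=\bigcup K_n'$ is open and connected, and it contains $C$. By (S1) and (S3), we have $S(\Omega)=\bigcap S(K_n)=P$. The maps $\Phi_n$ converge locally uniformly on $\Omega$ to a holomorphic map $\Phi$, with $|\Phi-\mathrm{id}|<\epsilon$ on $K_0$. Since $|\Phi-\Phi_{n+1}|<1$ on $K_n'$, the image of $\Phi$ contains $B_{R_n-1}$. So $\Phi$ is onto $\C^2$. In particular it is non-degenerate, and a non-degenerate limit of injective holomorphic maps is injective.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{line} and~\ref{main}]
Let $\Omega$ be as in Proposition~\ref{prescribe}, and put $G=\pi_1(\Omega \setminus C)$. Since $C$ is connected and $\Omega \cong \C^2$, the linking number identifies the abelianization of $G$ with $\Z$. Hence $\gamma \in [G,G]$. If $P \neq \emptyset$, then $\gamma \neq 1$ in $G$, so $G$ is non-abelian. For $C=\C \times \{0\}$, the embedding $\Phi|_C$ proves Theorem~\ref{line}.

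In general, $P$ is the set of odd primes $q$ for which some cocycle $G \to \C$ is non-zero on $\gamma$. This condition depends only on the abstract pair $(G,\gamma)$, because a change of generator of $G/[G,G]$ is undone by complex conjugation. The group $G$ is countable, so each isomorphism type of $G$ occurs for at most countably many sets $P$. There are continuum many sets $P$, and Theorem~\ref{main} follows.
\end{proof}

\begin{remark}
If $P \neq \emptyset$, then $G$ is not finitely generated. Otherwise the argument with Nakayama's lemma in Lemma~\ref{homology}, applied to the first homology of $G$ relative to a meridian, would give $H^1(\Omega;\LL_q)=0$ for all $q$. We do not know whether the complement of a properly embedded holomorphic copy of $\C$ can have a finitely generated non-abelian fundamental group. Our proof also leaves open the case of infinite topological type, since Lemma~\ref{homology} relies on the compact set $C_0$.
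\end{remark}

\section{Unknotted discs}

Proper embeddings of the disc can be built from alternating shears of high degree, an idea due to Kasahara and Nishino (see~\cite{Ste}). We obtain Theorem~\ref{disc} by keeping track of critical values in such a construction. Let us call a pair \emph{standard} if it is diffeomorphic to $(\R^4,\R^2)$. The following consequence of the disc theorem is well known (compare~\cite[\S2.2]{G}).

\begin{lemma} \label{union}
Let $L \subset \R^4$ be a smooth surface, and let $\Omega$ be the union of open sets $U_0 \Subset U_1 \Subset \ldots$ in $\R^4$. If every pair $(U_n,U_n \cap L)$ is standard, then so is $(\Omega,\Omega \cap L)$.
\end{lemma}

\begin{proof}
Let $e$ be an embedding of a closed ball about $0$ in $\R^4$, such that $e^{-1}(\R^2)$ is the equatorial disc. Then $e$ extends to a diffeomorphism of $(\R^4,\R^2)$. Indeed, we may assume that $e(0)=0$. The maps $e(tz)/t$ form an isotopy from a linear automorphism of the pair to $e$, and this isotopy can be extended by a compactly supported vector field tangent to $\R^2$.

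Given a diffeomorphism $e_n: (\R^4,\R^2) \to (U_n,U_n \cap L)$, choose $\rho_n>\rho_{n-1}+1$ with $e_n(B_{\rho_n}) \supset \ol{U}_{n-1}$. By the above, we can choose $e_{n+1}$ to agree with $e_n$ on $\ol{B}_{\rho_n}$. The limit of the $e_n$ is the required diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disc}]
Let $L=\C \times \{0\}$ and $R_n=n+1$. Starting from $(u_0,v_0)=(x,y)$, we construct polynomial automorphisms $(u_n,v_n)$ such that
\begin{enumerate}
\item[(a)] $u_n|_L$ is non-constant, and its critical values lie in $R_n\Delta$,
\item[(b)] $|v_n|<R_n$ and $|x|<2$ on the compact set $L \cap \{|u_n| \leq R_n\}$.
\end{enumerate}
Suppose that $(u,v)=(u_n,v_n)$ is given, and write $R=R_n$. Choose $0<\eta<1/2$ such that the inequalities in (b) still hold on $L \cap \{|u| \leq R+2\eta\}$. For large $N$, put
$$w=v+\Big(\frac{u}{R+\eta}\Big)^N, \qquad (u_{n+1},v_{n+1})=(w,u).$$
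Let a dot denote differentiation along $L$. On $L \cap \{|u| \geq R\}$, the function $\dot u$ has no zeros, and $|v|$ and $|u\dot v/\dot u|$ are bounded by a fixed polynomial in $|u|$. For large $N$, the set $L \cap \{|w| \leq R+1\}$ thus lies in $\{|u|<R+2\eta\}$. This proves (b), and shows that $w|_L$ is non-constant. At a critical point of $w|_L$ with $|u| \geq R$, we have
$$\Big(\frac{u}{R+\eta}\Big)^N=-\frac{u\dot v}{N\dot u}.$$
For large $N$, this forces $|u|<R+2\eta$, and then $w-v=O(1/N)$. Where $|u| \leq R$, the difference $w-v$ also tends to zero. So all critical values of $w|_L$ have modulus less than $R+1$, which proves (a).

Put $U_n=\{|u_n|<R_n,\ |v_n|<R_n\}$. Let $\Phi_n=(u_n,v_n)$ for even $n$, and $\Phi_n=(v_n,u_n)$ for odd $n$. By taking $N$ large, we ensure that $|\Phi_{n+1}-\Phi_n|<2^{-n-2}$ on $\ol{U}_n$. Then $U_n \Subset U_{n+1}$. As in the proof of Proposition~\ref{prescribe}, the maps $\Phi_n$ converge to a biholomorphism $\Phi$ from $\Omega=\bigcup U_n$ onto $\C^2$.

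By (b), a radial stretch in the variable $v_n$ identifies $U_n$ with the cylinder $\{|u_n|<R_n\}$ and fixes $U_n \cap L$. By (a), $L$ is an unbranched covering of the region $\{|u_n| \geq R_n-\delta\}$ of the $u_n$-plane, for some $\delta>0$. Over this region, the pair $(\C^2,L)$ is a product in the radial direction. Hence $(U_n,U_n \cap L)$ is diffeomorphic to $(\C^2,L)$, and $(\Omega,\Omega \cap L)$ is standard by Lemma~\ref{union}. In particular, $\Omega \cap L$ is a simply connected domain in $L$. It is bounded by (b), so it is biholomorphic to $\Delta$. The restriction of $\Phi$ to this domain is the required embedding.
\end{proof}

\end{document}
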